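\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\SS{\mathbb{S}}
\def\DD{\mathbb{D}}
\def\pa{\partial}
\def\na{\nabla}
\def\eps{\varepsilon}
\def\calA{\mathcal{A}}
\def\calR{\mathcal{R}}
\def\calX{\mathcal{X}}
\def\Scal{\operatorname{Scal}}
\def\Re{\operatorname{Re}}
\def\app{\mathrm{app}}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\ }

\title{The cubic wave equation on ultracompact stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the defocusing cubic wave equation on static, asymptotically flat spacetimes with a stable light ring. The slow decay of linear waves and numerical simulations have suggested that small solutions can be turbulent in this situation. We prove that this happens for the conformally invariant equation on every Schwarzschild star of constant density with radius between $9M/4$ and $3M$, and for $\Box_g\phi=\phi^3$ on an explicit smooth, compactly supported perturbation of Minkowski space. For every $s>3/2$, smooth compactly supported data which are arbitrarily small in $H^s\times H^{s-1}$ can generate solutions which become arbitrarily large in $H^s$. These solutions are superpositions of spherical harmonics concentrating on a closed geodesic. A M\"obius symmetry of the resonant system converts their nonlinear frequency shifts into a transfer of energy to high frequencies.
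\end{abstract}

\maketitle

\section{Introduction and main results}

Let $N$ be a positive function and $h$ a Riemannian metric on $\RR^3$. They define a static metric $g=-N^2dt^2+h$ on $\RR\times\RR^3$, with wave operator
$$\Box_g\phi=-\frac{1}{N^2}\pa_t^2\phi+\frac{1}{N\sqrt{\det h}}\,\pa_i\big(N\sqrt{\det h}\,h^{ij}\pa_j\phi\big).$$
This paper deals with real solutions of the defocusing cubic wave equation
\begin{equation}\label{nlw}
\Box_g\phi-V\phi=\phi^3,\qquad (\phi,\pa_t\phi)(t=0)=(\phi_0,\phi_1).
\end{equation}
The two cases of interest are the minimal coupling $V=0$ and the conformal coupling $V=\Scal_g/6$, where $\Scal_g$ is the scalar curvature.

On Minkowski space, small solutions of \eqref{nlw} disperse and their higher Sobolev norms stay small. We ask whether this stability can be destroyed by a \emph{stable light ring}, that is, by a stably trapped circular null geodesic. Such geodesics occur inside ultracompact stars. Linear waves then have bounded energies of all orders, but their local energy decays only logarithmically \cite{burq,keir}. This led Keir \cite{keir} and Cardoso et al.\ \cite{cardoso} to suggest a nonlinear instability. Benomio, C\'ardenas-Avenda\~no, Pretorius and Sullivan \cite{BCPS} studied $\Box_g\phi=\phi^3$ numerically on an asymptotically flat model with stable trapping, and observed a turbulent growth of the higher derivatives of small solutions. To our knowledge, such a growth has not been proved for this equation on any asymptotically flat spacetime.

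The closest rigorous result is due to Kehle and Moschidis \cite{KM}. They obtain the inflation of higher Sobolev norms for a quasilinear wave equation on Schwarzschild-AdS, with reflecting boundary conditions and generic mass. On tori, arbitrarily large growth goes back to \cite{CKSTT} for the Schr\"odinger equation and to \cite{GG} for the half-wave equation, and unbounded orbits are constructed in the recent preprints \cite{chen1,chen2}. In all these situations, waves cannot escape to infinity.

We now describe our geometric setting. Denote by $R_\alpha$ the rotation of angle $\alpha$ around the vertical axis of $\RR^3$.

\begin{assumption}\label{H1}
The coefficients $N$ and $h$ are Lipschitz continuous, $V$ is measurable, and all three are invariant under the rotations $R_\alpha$. Moreover, for some $C>0$,
$$C^{-1}\le N\le C,\qquad C^{-1}\mathrm{Id}\le h\le C\,\mathrm{Id},\qquad |V(x)|\le C(1+|x|)^{-2}.$$
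\end{assumption}

Under this assumption, the embedding $H^1\subset L^6$ and the conservation of energy show in the usual way that \eqref{nlw} has a unique global solution for all data in $H^1\times L^2$. This solution is smooth if the coefficients and the data are.

The second assumption concerns only a neighborhood of the light ring. On the unit sphere $\SS^3\subset\RR^4$, we use the complex coordinate $z=x_1+ix_2$, so that $\{|z|=1\}$ is a closed geodesic.

\begin{assumption}\label{H2}
There exist a bounded, rotation invariant open set $U\subset\RR^3$, a number $\rho_0\in(0,1)$ and a smooth diffeomorphism identifying $U$ with $\{|z|>\rho_0\}\subset\SS^3$, under which $R_\alpha$ becomes $(z,x_3,x_4)\mapsto(e^{i\alpha}z,x_3,x_4)$. On $U$, the function $N$ is smooth and, after a rescaling of time,
$$g=N^2(-dt^2+g_{\SS^3}),\qquad V=\Scal_g/6 .$$
\end{assumption}

Our main result is the following one.

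\begin{theorem}\label{theo1}
Let Assumptions \ref{H1} and \ref{H2} hold, and let $s>3/2$. For all $\delta>0$ and $K>0$, there exist real functions $\phi_0,\phi_1\in C_0^\infty(U)$ and a time $T>0$ such that the solution of \eqref{nlw} satisfies
$$\|\phi_0\|_{H^s(\RR^3)}+\|\phi_1\|_{H^{s-1}(\RR^3)}\le\delta,\qquad \|\phi(T)\|_{H^s(U)}\ge K.$$
\end{theorem}

The theorem applies to the most classical model of an ultracompact star, and also to the minimally coupled equation on a smooth spacetime.

\begin{proposition}\label{propex}
Assumptions \ref{H1} and \ref{H2} are satisfied in the following cases.
\begin{itemize}
\item[(i)] The metric $g$ is that of the Schwarzschild star of constant density, with mass $M$ and radius $r_*\in(9M/4,3M)$, and $V=\Scal_g/6$.
\item[(ii)] $V=0$, and $g$ is a smooth, static, spherically symmetric metric which is the Minkowski metric for $r\ge3$ and equals
$$\Big(\frac{r}{\sin r}\Big)^2(-dt^2+dr^2)+r^2g_{\SS^2}\qquad\mbox{for }r\le2 .$$
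\end{itemize}
\end{proposition}

Let us comment on these statements. The interval in (i) is the whole range between the Buchdahl limit and the radius at which light rings disappear, and no parameter has to be generic. All the energies of integer order $s\ge2$ are covered, whereas in case (ii) the energy of order $s=1$ is controlled by the conservation law. The range $1<s\le3/2$ is left open. Our proof uses the exact resonances provided by Assumption \ref{H2}, so it does not cover an arbitrary stable light ring, nor the particular metric of \cite{BCPS}. It gives arbitrarily large growth, but not a single solution with unbounded norm.

Near the light ring, our solutions are governed by the resonant system
\begin{equation}\label{res}
i\frac{da_n}{d\tau}=\sum_{n_1+n_3=n+n_2}\frac{a_{n_1}\overline{a_{n_2}}a_{n_3}}{n_1+n_3+1},\qquad n\ge0,
\end{equation}
where all the indices are nonnegative integers. We identify the sequence $(a_n)$ with the function $u(z)=\sum a_nz^n$ on the unit disc and we set
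$$\|u\|_\sigma^2=\sum_{n\ge0}\big(n+\tfrac12\big)^{2\sigma}|a_n|^2,\qquad |u|_k=\sum_{n\ge0}(n+1)^k|a_n| .$$
Let $\calX$ be the space of those $u$ for which every $|u|_k$ is finite. These are the holomorphic functions on the disc which are smooth up to the boundary. Theorem \ref{theo1} will be deduced from our second result.

\begin{theorem}\label{theo2}
Let $\sigma>1$ and $K>0$. There exist a solution $u\in C^\infty(\RR,\calX)$ of \eqref{res} and $\tau_*>0$ such that $\|u(0)\|_\sigma=1$ and $\|u(\tau_*)\|_\sigma\ge K$.
\end{theorem}

The starting point of our proof is the instability argument of G\'erard and M\'ehats \cite{GM} for the Schr\"odinger-Poisson system on $\SS^2$, which follows \cite{BGT,gerard}. One works with the harmonics $(x_1+ix_2)^n$, in a class of functions with a rotational symmetry. An extremal property keeps the solution close to an explicit state, and a nonlinear frequency shift eventually produces a phase of order one. In those works, this phase separates two nearby solutions. Here it rotates a small wave packet around the ring, and we observe the packet in a strongly boosted frame. The rotation carries it from a point where the boost lowers frequencies to a point where the boost raises them.

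System \eqref{res} belongs to the family of maximally rotating systems derived by Craps, Evnin and Luyten \cite{CEL}, following \cite{conformal}. Its additional conservation law is known, see \cite{BBE}. The stability argument in Step 2 below is close to the one given in \cite{BHP} for a related system. A noncompact symmetry group was used to produce growth of norms by Schwinte and Thomann \cite{ST}, for coupled Lowest Landau Level equations.

\section{The resonant system on the disc}

In this section we prove Theorem \ref{theo2}. We write $\|\cdot\|=\|\cdot\|_0$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2$ of the unit circle, with normalized length. The normalized area measure on the unit disc $\DD$ is denoted by $dA$. We set $\Lambda=z\pa_z+\frac12$, so that $\|u\|_\sigma=\|\Lambda^\sigma u\|$.

\subsection{Symmetries and conservation laws}

Section \ref{sect3} requires a small deformation of \eqref{res}. For $\beta\ge1$, consider
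\begin{equation}\label{resbeta}
i\pa_\tau u=\calR_\beta(u),\qquad \calR_\beta(u)_n=\sum_{n_1+n_3=n+n_2}\frac{a_{n_1}\overline{a_{n_2}}a_{n_3}}{n_1+n_3+\beta}.
\end{equation}

\begin{lemma}\label{lemcauchy}
For every datum in $\calX$, \eqref{resbeta} has a unique solution $u^\beta\in C^\infty(\RR,\calX)$, and $\|u^\beta\|$ is constant. As $\beta\to1$, $u^\beta$ and its time derivatives converge to those of $u^1$ in every norm $|\cdot|_k$, locally uniformly in time.
\end{lemma}

\begin{proof}
Since $n\le n_1+n_3$ in the sum, $\calR_\beta$ comes from a trilinear map which is bounded for each norm $|\cdot|_k$, and
$$|\calR_\beta(u)|_k\le C_k|u|_0^2|u|_k,\qquad |\calR_\beta(u)-\calR_1(u)|_k\le C_k(\beta-1)|u|_k^3 .$$
This gives a local solution. Its norm $\|u\|$ is constant because $\langle\calR_\beta(u),u\rangle$ is real. Hilbert's inequality yields
$$|\calR_\beta(u)|_0\le|u|_0\sum_{n_1,n_3}\frac{|a_{n_1}||a_{n_3}|}{n_1+n_3+1}\le\pi\|u\|^2|u|_0 .$$
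The Gronwall lemma then bounds $|u|_0$, and next every $|u|_k$, on bounded time intervals. It also gives the convergence.
\end{proof}

For the rest of this section, $\beta=1$. Since $\int_\DD|z|^{2\ell}dA=1/(\ell+1)$, equation \eqref{res} means that
\begin{equation}\label{weak}
i\langle\pa_\tau u,v\rangle=\int_\DD|u|^2u\,\overline v\,dA\qquad\mbox{for all }v\in\calX .
\end{equation}
Denote by $(u^2)_\ell$ the Taylor coefficients of $u^2$. By Cauchy-Schwarz, $|(u^2)_\ell|^2\le(\ell+1)\sum_n|a_n|^2|a_{\ell-n}|^2$, whence Carleman's inequality
\begin{equation}\label{carleman}
H(u):=\int_\DD|u|^4dA=\sum_{\ell\ge0}\frac{|(u^2)_\ell|^2}{\ell+1}\le\|u\|^4 .
\end{equation}
Constant functions achieve equality.

\begin{lemma}\label{lemmobius}
For $p\in(0,1)$, the operator
$$S_pu(z)=\frac{\sqrt{1-p^2}}{1-pz}\,u\Big(\frac{z-p}{1-pz}\Big)$$
is a bijection of $\calX$. It preserves $\langle\cdot,\cdot\rangle$ and maps solutions of \eqref{res} to solutions. Moreover,
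\begin{equation}\label{Lambdap}
\Lambda_p:=S_p^{-1}\Lambda S_p=X\pa_z+\tfrac12X',\qquad X(z)=\frac{p+(1+p^2)z+pz^2}{1-p^2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $S_pu=(\Phi')^{1/2}\,u\circ\Phi$, where $\Phi(z)=(z-p)/(1-pz)$ is an automorphism of $\DD$. Its Jacobian is $|\Phi'|$ on the circle and $|\Phi'|^2$ on the disc. Hence both sides of \eqref{weak} are unchanged when $u,v$ are replaced by $S_pu,S_pv$.

Next, one checks that $z\Phi'(z)=X(\Phi(z))$. Differentiating gives $X'(\Phi)=1+z\Phi''/\Phi'$, and \eqref{Lambdap} follows from the chain rule.
\end{proof}

The operator $\Lambda_p$ is positive and selfadjoint on the Hardy space, and $\|S_pu\|_\sigma=\|\Lambda_p^\sigma u\|$.

\begin{lemma}\label{lemcons}
The following quantities are constant along the solutions of \eqref{res} in $\calX$:
$$\|u\|^2,\qquad H(u),\qquad E(u)=\sum_{n\ge1}n|a_n|^2,\qquad Z(u)=\sum_{n\ge0}(n+1)a_{n+1}\overline{a_n}.$$
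\end{lemma}

\begin{proof}
Taking $v=\pa_\tau u$ in \eqref{weak} gives the conservation of $H$. For $v=z\pa_zu$, the right-hand side of \eqref{weak} equals $\frac12\sum_\ell\frac{\ell}{\ell+1}|(u^2)_\ell|^2$, which is real. Hence $E$ is conserved, and so is $\langle\Lambda u,u\rangle$.

Applying this to the solution $S_pu$ shows that
$$\langle\Lambda_pu,u\rangle=\frac{(1+p^2)\langle\Lambda u,u\rangle+2p\Re Z(u)}{1-p^2}$$
is constant. Thus $\Re Z$ is conserved. Finally, $u(\tau,e^{i\alpha}z)$ is also a solution, and this rotation multiplies $Z$ by $e^{i\alpha}$.
\end{proof}

\subsection{An instability result}

\begin{proof}[Proof of Theorem \ref{theo2}]
If $u$ is a solution, so is $c\,u(c^2\tau)$ for every $c>0$. It is therefore enough to make the ratio of the final and initial norms arbitrarily large.

\step{Step 1. Choice of the data.}
Let $\Gamma\ge3$ and $p=(\Gamma-1)/(\Gamma+1)$. On the unit circle, the function
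$$\mu(z)=\frac{X(z)}{z}=\frac{|1+pz|^2}{1-p^2}$$
satisfies $\mu(-1)=1/\Gamma$ and $\mu(1)=\Gamma$. Set $P(z)=c_J(1-z)^J$, normalized by $\|P\|=1$, and $Q(z)=P(-z)$. As $J\to\infty$, the densities $|P|^2$ and $|Q|^2$ converge to the Dirac masses at $-1$ and at $1$. We fix an integer $k\ge\sigma$, and then $J$, in such a way that
$$\|\mu^kP\|\le\frac12,\qquad\|(\mu-\Gamma)Q\|\le\frac{\Gamma}{32}.$$

Let $\lambda$ be a large integer. By \eqref{Lambdap}, every Laurent polynomial $Y$ satisfies
$$\Lambda_p(z^\lambda Y)=z^\lambda\big(\lambda\mu Y+XY'+\tfrac12X'Y\big)$$
on the circle. Consequently, for $\lambda$ large enough,
\begin{equation}\label{packets}
\|\Lambda_p^k(z^\lambda P)\|\le\lambda^k,\qquad\|(\Lambda_p-\lambda\Gamma)(z^\lambda Q)\|\le\frac{\lambda\Gamma}{16}.
\end{equation}
We define $\Theta=\|\Lambda_p^\sigma1\|$ and $\eta=\Theta\lambda^{-\sigma}$, and we let $u$ be the solution of \eqref{res} with
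$$u(0)=1+\eta\,z^\lambda P .$$
Below, the symbols $O$ and $o$ refer to the limit $\lambda\to\infty$, with $\Gamma$ and $J$ fixed, and they are uniform in $\tau$. The hypothesis $\sigma>1$ is used through
\begin{equation}\label{small}
\lambda\eta\to0 .
\end{equation}

\step{Step 2. The solution stays close to the constants.}
Write $u=a_0+w$, where $w=\sum_{n\ge1}a_nz^n$. We claim that, for $\lambda$ large,
\begin{equation}\label{rigid}
\|w(\tau)\|\le2\eta\qquad\mbox{for all }\tau\in\RR .
\end{equation}

First, $\|w\|^2\le E\le(\lambda+J)\eta^2=o(\eta)$, and
\begin{equation}\label{mass}
|a_0|^2=1+\eta^2-\|w\|^2=1+o(1).
\end{equation}
Next, we have $\sum_{n\ge1}(n+1)|a_{n+1}||a_n|\le2E$ at all times, and $a_1(0)=0$. The conservation of $Z$ therefore gives $|a_0||a_1|\le4E$, so that $a_1=o(\eta)$.

To control the other modes, we expand $u^2=a_0^2+2a_0w+w^2$. The constant $a_0^2$ is orthogonal in $L^2(\DD)$ to the other two terms. Using \eqref{carleman} for $w$, we find
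$$\|u\|^4-H(u)=2|a_0|^2\sum_{n\ge1}\frac{n-1}{n+1}|a_n|^2+O(\|w\|^3).$$
The left-hand side is conserved, and at $\tau=0$ it is at most $2\eta^2+O(\eta^3)$. Since $\frac{n-1}{n+1}\ge\frac13$ for $n\ge2$, we obtain
$$\tfrac23|a_0|^2\big(\|w\|^2-|a_1|^2\big)\le2\eta^2+o(\eta^2)+o(\|w\|^2).$$
Hence $\|w\|^2\le(3+o(1))\eta^2$, which proves \eqref{rigid}.

\step{Step 3. The nonlinear frequency shift.}
The constant mode shifts the frequency of the mode $n$ by $2/(n+1)$. Accordingly, writing $P=\sum P_jz^j$, we introduce
$$W(\tau,z)=\sum_nW_n(\tau)z^n=\sum_{j=0}^JP_j\,e^{-2i\tau/(\lambda+j+1)}z^{\lambda+j}.$$
It satisfies $|W(\tau,z)|\le|P|_0|z|^\lambda$ on $\DD$. We take $v=W$ in \eqref{weak} and we expand $|u|^2u$. The terms $|a_0|^2a_0$ and $a_0^2\overline w$ do not contribute, because $W$ and $wW$ are holomorphic and vanish at the origin. It follows that
\begin{align*}
i\frac{d}{d\tau}\langle w,W\rangle={}&2(|a_0|^2-1)\sum_n\frac{a_n\overline{W_n}}{n+1}\\
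&+\int_\DD\big(2a_0|w|^2+\overline{a_0}w^2+|w|^2w\big)\overline W\,dA .
\end{align*}
By \eqref{rigid} and \eqref{mass}, the first term is $O(\eta^3/\lambda)$. The mean value of $|w|^2$ on any circle centered at $0$ is at most $\|w\|^2$. Together with \eqref{carleman}, this gives
$$\int_\DD|w|^2|z|^\lambda dA\le\frac{2\|w\|^2}{\lambda},$$
$$\int_\DD|w|^3|z|^\lambda dA\le H(w)^{1/2}\Big(\int_\DD|w|^2|z|^{2\lambda}dA\Big)^{1/2}\le\frac{\|w\|^3}{\sqrt\lambda}.$$
Therefore $\frac{d}{d\tau}\langle w,W\rangle=O(\eta^2/\lambda)$. At the time $\tau_*=\pi\lambda^2/2$, we deduce from \eqref{small} that
$$\langle w(\tau_*),W(\tau_*)\rangle=\eta+O(\lambda\eta^2)=\eta\,(1+o(1)).$$

On the other hand, $\lambda^2/(\lambda+j+1)=\lambda-j-1+O(1/\lambda)$ for $0\le j\le J$. Hence
$$\big\|W(\tau_*)-(-1)^{\lambda-1}z^\lambda Q\big\|=O(1/\lambda),$$
which means that the packet has made half a turn. Using \eqref{rigid} again, we get for $\lambda$ large
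\begin{equation}\label{halfturn}
|\langle w(\tau_*),z^\lambda Q\rangle|\ge\tfrac34\eta .
\end{equation}

\step{Step 4. The boosted solution.}
By Lemma \ref{lemmobius}, $S_pu$ is a solution of \eqref{res}. Interpolation and \eqref{packets} give $\|\Lambda_p^\sigma(z^\lambda P)\|\le\lambda^\sigma$, so that
$$\|S_pu(0)\|_\sigma\le\Theta+\eta\lambda^\sigma=2\Theta .$$
Let $\Pi$ be the spectral projector of $\Lambda_p$ on $[\lambda\Gamma/2,+\infty)$. The second inequality of \eqref{packets} implies that $\|(1-\Pi)(z^\lambda Q)\|\le1/8$. Combining this with \eqref{rigid} and \eqref{halfturn}, we obtain $\|\Pi w(\tau_*)\|\ge\eta/2$. Finally,
$$\|S_pu(\tau_*)\|_\sigma\ge\|\Lambda_p^\sigma w(\tau_*)\|-|a_0(\tau_*)|\,\Theta\ge\Big(\frac12\Big(\frac\Gamma2\Big)^\sigma-2\Big)\Theta .$$
The ratio of the two norms is at least $\frac14(\Gamma/2)^\sigma-1$. Since $\Gamma$ is arbitrary, the theorem is proved.
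\end{proof}

\section{Asymptotic analysis}\label{sect3}

We now transfer Theorem \ref{theo2} to the wave equation. Let $\calA=1-\Delta_{\SS^3}$. The operator $\Box_g-\Scal_g/6$ is conformally covariant, and $\RR\times\SS^3$ has scalar curvature $6$. Assumption \ref{H2} therefore implies that, on $\RR\times U$,
\begin{equation}\label{conf}
\Box_g\phi-V\phi-\phi^3=-N^{-3}\big(\pa_t^2\psi+\calA\psi+\psi^3\big),\qquad\psi=N\phi .
\end{equation}
We first build an approximate solution on $\RR\times\SS^3$ which is concentrated near $\{|z|=1\}$. We then compare it with an exact solution of \eqref{nlw}.

The sphere $\SS^3$ carries its normalized measure, for which $z$ is uniformly distributed on $\DD$. We set $\|\psi\|_{H^s}=\|\calA^{s/2}\psi\|_{L^2}$. A function has \emph{azimuthal number} $m$ if the rotation $R_\alpha$ multiplies it by $e^{im\alpha}$. The spherical harmonics of degree $d$ have eigenvalue $(d+1)^2$ for $\calA$. Those with azimuthal number $m$ have degree $d\ge|m|$, and for $d=m$ they are multiples of $z^m$. Note that
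$$\|z^j\overline z^k\|_{L^2}^2=\frac1{j+k+1}.$$

\subsection{Estimating the nonresonant terms}

\begin{lemma}\label{lemresolv}
Let $\rho\in(0,1)$ and $q\ge1$, and let $L$ be large enough. Let $m,\omega$ be integers with $|m|\ge L$ and $|\omega-m|\le3$. Assume that $F$ has azimuthal number $m$, is orthogonal to $\ker(\calA-\omega^2)$, and satisfies
$$\|F\|_{L^2}\le L^{-1/2},\qquad|F|\le2|z|^{|m|}.$$
Then the solution $G$ of $(\calA-\omega^2)G=F$ which is orthogonal to this kernel has azimuthal number $m$ and satisfies
\begin{gather}
\|G\|_{H^1}+|m|\,\|G\|_{L^2}\le CL^{-1/2},\qquad\|G\|_{L^\infty}\le C\|G\|_{H^2}\le C|m|L^{-1/2},\label{G1}\\
\|G\|_{H^1(|z|<\rho)}\le C_{\rho,q}\,L^{-q}.\label{G2}
\end{gather}
\end{lemma}

\begin{proof}
The operator $\calA$ commutes with rotations. If $l$ is a positive integer different from $|\omega|$, then $|l^2-\omega^2|\ge l+|\omega|$. This gives the first estimate in \eqref{G1}. The second one follows from $\calA G=F+\omega^2G$ and the Sobolev embedding.

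To prove \eqref{G2}, let $\theta$ be a smooth real function of $|z|^2$, supported in $\{|z|\le\rho'\}$ for some $\rho'<1$. An integration by parts yields
$$\|\na(\theta G)\|_{L^2}^2+(1-\omega^2)\|\theta G\|_{L^2}^2=\Re\int\theta^2F\overline G+\int|\na\theta|^2|G|^2 .$$
The generator of the rotations has length $|z|$, so that $|m|\,|\theta G|\le\rho'|\na(\theta G)|$. For $L$ large, the left-hand side is thus bounded from below by $c\|\na(\theta G)\|^2_{L^2}$, with $c>0$ depending only on $\rho'$. Hence
$$\|\na(\theta G)\|_{L^2}+|m|\,\|\theta G\|_{L^2}\le C_\theta\big(\|G\|_{L^2(|z|\le\rho')}+(\rho')^{|m|}\big).$$
We apply this inequality successively to finitely many nested cut-off functions, all equal to $1$ on $\{|z|\le\rho\}$. Each application gains a factor $1/|m|$ in $L^2$, and \eqref{G2} follows.
\end{proof}

\subsection{Approximation on the Einstein cylinder}

Fix $\sigma>1$, $\delta_0>0$, $\tau_*>0$ and $u_0\in\calX$. For a large integer $L$, we set
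\begin{equation}\label{param}
\begin{gathered}
m_n=(2n+1)L,\qquad\beta=1+\frac1{2L},\qquad\eps=\delta_0L^{-\sigma},\\
\nu=\frac{3\eps^2}{4L},\qquad\kappa=\eps L^{1/2}.
\end{gathered}
\end{equation}
Here $\nu$ is the speed of the slow dynamics and $\kappa$ is the size of the solution in the energy norm. Let $(a_n^L)$ be the solution of \eqref{resbeta} with datum $u_0$, and define
$$f(t)=\sum_{n\ge0}a_n^L(\nu t)\,e^{-i(m_n+1)t}z^{m_n},\qquad\psi_0=\eps(f+\overline f).$$
We call a function \emph{symmetric} if it changes sign under $R_{\pi/L}$. Equivalently, its azimuthal Fourier series contains only odd multiples of $L$.

\begin{proposition}\label{propapp}
There exists a real symmetric function $\psi_1$ such that $\psi=\psi_0+\psi_1$ satisfies, for $0\le t\le\tau_*/\nu$ and $L$ large,
\begin{gather}
\|\psi_1\|_{H^1}+\|\pa_t\psi_1\|_{L^2}+L\|\psi_1\|_{L^2}\le C\nu\kappa,\qquad\|\psi\|_{L^\infty}\le C\eps,\label{A1}\\
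\|\pa_t^2\psi+\calA\psi+\psi^3\|_{L^2}\le C\nu^2\kappa,\label{A2}\\
\|\psi\|_{H^1(|z|<\rho)}\le C_{\rho,q}\,L^{-q}\qquad\mbox{for all }\rho<1\mbox{ and }q\ge1 .\label{A3}
\end{gather}
The constants do not depend on $L$ or $t$.
\end{proposition}

\begin{proof}
We have $\psi_0^3=\eps^3(f^3+3f^2\overline f)+\mathrm{c.c.}$, where c.c.\ stands for the complex conjugate.

\step{Step 1. The resonant terms.}
The terms of $f^3$ are multiples of $e^{-i(m+3)t}z^m$, with $m\ge3L$. Since $z^m$ has eigenvalue $(m+1)^2$, it is orthogonal to $\ker(\calA-(m+3)^2)$.

The terms of $f^2\overline f$ are
$$a^L_{n_1}\overline{a^L_{n_2}}a^L_{n_3}\,e^{-i(m+1)t}z^j\overline z^k,\qquad j=m_{n_1}+m_{n_3},\quad k=m_{n_2},\quad m=j-k .$$
Here $m$ is an odd multiple of $L$. If $m<0$, the kernel of $\calA-(m+1)^2$ consists of harmonics of degree $|m|-2$, and it is orthogonal to $z^j\overline z^k$. If $m>0$, then $m=m_n$ with $n=n_1+n_3-n_2$. In this case, the projection of $z^j\overline z^k$ on that kernel is
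$$\frac{m+1}{j+1}\,z^m=\frac{m_n+1}{2L(n_1+n_3+\beta)}\,z^{m_n},$$
and the coefficient of $z^m$ is at most $1$.

Subtracting these projections, we obtain
\begin{equation}\label{decomp}
f^3+3f^2\overline f=\frac{3}{2L}\sum_n(m_n+1)\calR_\beta(a^L)_n\,e^{-i(m_n+1)t}z^{m_n}+\sum_\gamma b_\gamma(\nu t)\,e^{-i\omega_\gamma t}F_\gamma .
\end{equation}
The index $\gamma$ records the type of the term and the triple $(n_1,n_2,n_3)$. The coefficient $b_\gamma$ is the corresponding product of three amplitudes, multiplied by $1$ or $3$. Each pair $(F_\gamma,\omega_\gamma)$ satisfies the hypotheses of Lemma \ref{lemresolv}, with an azimuthal number $m_\gamma$ which is an odd multiple of $L$ and obeys $|m_\gamma|\le3L(n_1+n_2+n_3+1)$. By Lemma \ref{lemcauchy},
\begin{equation}\label{sumb}
\sum_\gamma\frac{|m_\gamma|}{L}\big(|b_\gamma|+|b_\gamma'|+|b_\gamma''|\big)\le C\qquad\mbox{on }[0,\tau_*].
\end{equation}

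\step{Step 2. The corrector.}
Let $G_\gamma$ be the function associated with $F_\gamma$ by Lemma \ref{lemresolv}, and set
$$\psi_1=-\eps^3\sum_\gamma b_\gamma(\nu t)\,e^{-i\omega_\gamma t}G_\gamma+\mathrm{c.c.}$$
Since $\eps^3L^{-1/2}=\frac43\nu\kappa$, the first estimate in \eqref{A1} follows from \eqref{G1} and \eqref{sumb}. The same inequalities give $\|\psi_1\|_{L^\infty}\le C\eps^3L^{1/2}\le C\eps$, and clearly $\|\psi_0\|_{L^\infty}\le C\eps$. Estimate \eqref{A3} holds for $\psi_1$ by \eqref{G2}. It holds for $\psi_0$ because $z^{m_n}$ and its gradient are exponentially small in $m_n$ on $\{|z|<\rho\}$.

\step{Step 3. The remainder.}
In $(\pa_t^2+\calA)\psi_0$, the coefficient of $e^{-i(m_n+1)t}z^{m_n}$ is
$$-2i\eps\nu(m_n+1)(a_n^L)'+\eps\nu^2(a_n^L)''.$$
By \eqref{resbeta} and the choice of $\nu$, the first of these terms cancels the contribution of the first sum in \eqref{decomp}. The corrector cancels the contribution of the second sum. What remains is
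\begin{align*}
\pa_t^2\psi+\calA\psi+\psi^3={}&\psi^3-\psi_0^3+\Big(\eps\nu^2\sum_n(a_n^L)''\,e^{-i(m_n+1)t}z^{m_n}\\
&\qquad+\eps^3\sum_\gamma(2i\nu\omega_\gamma b_\gamma'-\nu^2b_\gamma'')\,e^{-i\omega_\gamma t}G_\gamma+\mathrm{c.c.}\Big).
\end{align*}
In $L^2$, these three terms are bounded respectively by $C\eps^2\nu\kappa/L$, by $C\eps\nu^2L^{-1/2}$ and by $C\eps^3\nu L^{-1/2}$. Each bound is $O(\nu^2\kappa)$, which proves \eqref{A2}.
\end{proof}

\subsection{Proof of Theorem \ref{theo1}}

The comparison with an exact solution takes place over a time of order $1/\nu$. It is made possible by the symmetry, which gains a factor $1/L$ in the following lemma. For a function $r(t,x)$ on $\RR\times\RR^3$, we write
$$\|r(t)\|_{\mathcal E}=\|\na r(t)\|_{L^2(\RR^3)}+\|\pa_tr(t)\|_{L^2(\RR^3)}.$$

\begin{lemma}\label{lemenergy}
Every symmetric function $r\in H^1(\RR^3)$ satisfies
\begin{equation}\label{hardy}
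\Big\|\frac{r}{|x|}\Big\|_{L^2}\le\frac1L\|\na r\|_{L^2}.
\end{equation}
If $L$ is large and $r$ is a symmetric solution of $\Box_gr-Vr=F$ in the energy class, then
$$\|r(t)\|_{\mathcal E}\le C\|r(0)\|_{\mathcal E}+C\int_0^t\|F(t')\|_{L^2}\,dt',$$
where $C$ does not depend on $L$ or on $t\ge0$.
\end{lemma}

\begin{proof}
All the azimuthal numbers of $r$ have modulus at least $L$, and the generator of the rotations has length at most $|x|$. Parseval's identity on each circle gives \eqref{hardy}. By Assumption \ref{H1}, it follows that $\int|V|r^2dx\le CL^{-2}\|\na r\|^2_{L^2}$. For $L$ large, the energy of the linear equation,
$$\int\big(N^{-2}|\pa_tr|^2+|\na r|_h^2+Vr^2\big)N\sqrt{\det h}\,dx,$$
is therefore equivalent to $\|r\|^2_{\mathcal E}$. The conclusion is then the usual energy inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
Set $\sigma=s-\frac12>1$. We fix $\rho_0<\rho_1<\rho_2<1$ and a smooth function $\chi$ of $|z|$, equal to $0$ for $|z|\le\rho_1$ and to $1$ for $|z|\ge\rho_2$. For functions supported in the support of $\chi$, the Sobolev norms of $\SS^3$ and of $\RR^3$ are equivalent.

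Let $\delta_0>0$ and $K_0>0$ be parameters to be chosen at the end. Theorem \ref{theo2} provides a solution $u=\sum a_nz^n$ of \eqref{res} and a time $\tau_*$ with $\|u(0)\|_\sigma=1$ and $\|u(\tau_*)\|_\sigma\ge2K_0$. We use the notation of \eqref{param} and of Proposition \ref{propapp}, with $u_0=u(0)$ and $T=\tau_*/\nu$.

\step{Step 1. The initial data.}
We choose
$$\phi_0=\frac{2\eps\chi}{N}\Re f(0),\qquad\phi_1=\frac{2\eps\chi}{N}\Re\big(-i\calA^{1/2}f(0)\big).$$
These functions are real and symmetric, and they belong to $C^\infty_0(U)$. For $L\ge2$,
$$\|f(0)\|^2_{H^s}=\sum_n(m_n+1)^{2s-1}|a_n(0)|^2\le(3L)^{2\sigma}.$$
Consequently,
\begin{equation}\label{datasmall}
\|\phi_0\|_{H^s}+\|\phi_1\|_{H^{s-1}}\le C_1\delta_0,
\end{equation}
where $C_1$ depends only on $s$, on $\chi$ and on the geometry. By uniqueness, the corresponding solution $\phi$ of \eqref{nlw} is symmetric at all times.

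\step{Step 2. Comparison with the approximate solution.}
Let $\phi_\app=\chi\psi/N$, extended by zero outside $U$. We have
$$(\pa_t^2+\calA)(\chi\psi)+(\chi\psi)^3=\chi(\pa_t^2\psi+\calA\psi+\psi^3)+[\calA,\chi]\psi+(\chi^3-\chi)\psi^3 .$$
The last two terms are supported in $\{|z|\le\rho_2\}$. By \eqref{A1} and \eqref{A3}, they are smaller in $L^2$ than any power of $1/L$. Since $\nu^2\kappa$ is a constant times a power of $L$, we deduce from \eqref{conf} and \eqref{A2} that
$$\|\Box_g\phi_\app-V\phi_\app-\phi_\app^3\|_{L^2}\le C\nu^2\kappa\qquad\mbox{on }[0,T].$$

The difference $r=\phi-\phi_\app$ is symmetric. At $t=0$, it comes only from the corrector and from the slow time derivative of $f$, so that $\|r(0)\|_{\mathcal E}\le C\nu\kappa$. Set $y(t)=\|r(t)\|_{\mathcal E}$. The function $\phi_\app$ is bounded by $C\eps$ and supported in the bounded set $U$. Hence \eqref{hardy} and the Sobolev inequality give
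$$\|\phi^3-\phi_\app^3\|_{L^2}\le C\Big(\frac{\eps^2}{L}\,y+\eps y^2+y^3\Big).$$
Recall that $\eps^2/L=\frac43\nu$. By Lemma \ref{lemenergy}, for $0\le t\le T$,
$$y(t)\le C\nu\kappa+C\int_0^t(\nu+\eps y+y^2)\,y\,dt'.$$
As long as $\eps y+y^2\le\nu$, the Gronwall lemma yields $y\le C'\nu\kappa$, with $C'$ independent of $L$, because $\nu T=\tau_*$. Since $\eps$, $\nu$ and $\kappa$ tend to zero, this bound implies that $\eps y+y^2=o(\nu)$. By continuity, it holds on the whole interval $[0,T]$ when $L$ is large. Using \eqref{hardy} once more, we obtain
\begin{equation}\label{error}
\|r(T)\|_{L^2(U)}\le\frac{C\nu\kappa}{L}=o(\eps L^{-1/2}).
\end{equation}

\step{Step 3. The norm at time $T$.}
We fix $n_*$ such that
$$\sum_{n\le n_*}\big(n+\tfrac12\big)^{2\sigma}|a_n(\tau_*)|^2>K_0^2,$$
and we consider the orthonormal functions $e_n=\sqrt{m_n+1}\,z^{m_n}$ on $\SS^3$. Write
$$\chi N\phi=\chi^2\psi_0+\chi^2\psi_1+\chi Nr .$$
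By \eqref{A1} and \eqref{error}, the last two terms are $o(\eps L^{-1/2})$ in $L^2$ at time $T$. The function $\chi$ is invariant under rotations, and $(1-\chi^2)e_n$ is exponentially small. Moreover, $a_n^L(\tau_*)\to a_n(\tau_*)$ by Lemma \ref{lemcauchy}. Thus, for $n\le n_*$,
$$\big|\langle\chi N\phi(T),e_n\rangle_{L^2(\SS^3)}\big|=\frac{\eps}{\sqrt{m_n+1}}\,\big(|a_n(\tau_*)|+o(1)\big).$$
Since $e_n$ is an eigenfunction of $\calA$ and $m_n+1\ge2L(n+\frac12)$, we get
$$\|\chi N\phi(T)\|^2_{H^s(\SS^3)}\ge\eps^2(2L)^{2\sigma}\Big(\sum_{n\le n_*}\big(n+\tfrac12\big)^{2\sigma}|a_n(\tau_*)|^2-o(1)\Big)\ge\delta_0^2K_0^2$$
for $L$ large. It follows that
$$\|\phi(T)\|_{H^s(U)}\ge\frac{\delta_0K_0}{C_2},$$
where $C_2$ depends only on $s$, on $\chi$ and on the geometry. In view of \eqref{datasmall}, it remains to take $\delta_0=\delta/C_1$ and $K_0=C_2K/\delta_0$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{propex}}

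In both cases the metric is spherically symmetric. We use the spherical angles $(\theta,\varphi)$, for which $R_\alpha$ is the translation of $\varphi$.

\step{Case (i).}
Outside the star, $g$ is the Schwarzschild metric of mass $M$. Inside, set $r=a\sin\xi$ with $a^2=r_*^3/(2M)$, and let $\xi_*<\pi/2$ correspond to $r=r_*$. Then $\cos^2\xi_*=1-2M/r_*$, and the interior Schwarzschild solution reads
$$h=a^2(d\xi^2+\sin^2\xi\,g_{\SS^2}),\qquad N=\tfrac32\cos\xi_*-\tfrac12\cos\xi,\qquad0\le\xi\le\xi_* .$$
The condition $9M/4<r_*<3M$ means that $\frac19<\cos^2\xi_*<\frac13$. Setting $b=1/(3\cos\xi_*)$, this is equivalent to
$$\cos\xi_*<b<1 .$$
In particular, $N=\frac32\cos\xi_*\,(1-b\cos\xi)$ is bounded from below by a positive constant. The coefficients of $g$ are Lipschitz continuous across $r=r_*$. The scalar curvature is proportional to the density minus three times the pressure, so it is bounded and vanishes outside the star. Hence Assumption \ref{H1} holds.

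It is classical that the optical metric $N^{-2}h$ of the interior is round, see \cite{optical}. Indeed, define $\xi'$ by
$$\cos\xi'=\frac{\cos\xi-b}{1-b\cos\xi},\qquad\sin\xi'=\frac{\sqrt{1-b^2}\,\sin\xi}{1-b\cos\xi}.$$
Then $d\xi'=\sqrt{1-b^2}\,(1-b\cos\xi)^{-1}d\xi$, and therefore
$$N^{-2}h=c^2\big(d\xi'^2+\sin^2\xi'\,g_{\SS^2}\big),\qquad c=\frac{2a}{3\cos\xi_*\sqrt{1-b^2}}.$$
The sphere $\xi'=\pi/2$ is given by $\cos\xi=b$, so it lies strictly inside the star. After replacing $t$ by $t/c$, Assumption \ref{H2} holds with $z=\sin\xi'\sin\theta\,e^{i\varphi}$ and $\rho_0$ close enough to $1$.

\step{Case (ii).}
Assumption \ref{H1} is clear. For $r\le2$, we have
$$g=N^2\big(-dt^2+dr^2+\sin^2r\,g_{\SS^2}\big),\qquad N=\frac{r}{\sin r},$$
and this region contains the sphere $r=\pi/2$. Conformal covariance, applied to the constant function $1$, gives $\Scal_g=6N^{-3}\calA N$. For a function of $r$ alone,
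$$\calA N=-\frac{(N\sin r)''}{\sin r},$$
which vanishes here. Thus $V=0=\Scal_g/6$ for $r\le2$. Assumption \ref{H2} holds with $z=\sin r\sin\theta\,e^{i\varphi}$ and any $\rho_0\in(\sin2,1)$. \qed

\end{document}
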